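\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\title{A Linear Degree Bound for Markov Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\rr}{\mathbb{R}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\MV}{MV}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\spn}{span}

\begin{document}
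\maketitle

\begin{abstract}
We prove that every projective toric ideal is generated in degree at most an
absolute constant times the degree of its variety. Equivalently, the moves in a
minimal Markov basis of any log-linear model have degree at most a constant
times the normalized volume of the marginal polytope. This is the toric case of
the Eisenbud--Goto conjecture for ideal generators, in the form posed by
Sturmfels, up to a constant factor. The proof rests on a sufficient condition,
in terms of volumes of projections, for a system $Aw=c$ to have a nonnegative
integer solution.
\end{abstract}

\section{Introduction}

Let $A$ be an integer matrix with $n$ columns. We call $A$ \emph{homogeneous}
if its row space contains $(1,\ldots,1)$. A homogeneous matrix defines a
log-linear model, in which a table $u\in\nn^n$ has sufficient statistics $Au$.
The tables with given sufficient statistics form a \emph{fiber}. A \emph{move}
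is a vector $g=g^+-g^-\in\ker_\zz(A)$, and its \emph{degree} is the sum of the
entries of $g^+$. A \emph{Markov basis} is a set of moves that connects every
fiber. Diaconis and Sturmfels \cite{DS} showed that a set of moves is a Markov
basis exactly when the binomials $x^{g^+}-x^{g^-}$ generate the toric ideal
$I_A$.

How complicated can the moves of a minimal Markov basis be? Ho\c{s}ten and
Sullivant \cite{HS} proved that they stay bounded for a hierarchical model in
which one table dimension grows. For an arbitrary model, the expected answer
is given by the \emph{normalized volume} $\vol(A)$ of the convex hull of the
columns, which is the degree of the projective toric variety of $A$. The
following is the toric case of \cite[Conjecture 4.1]{St}. It would follow from
the regularity conjecture of Eisenbud and Goto \cite{EG} for toric varieties.

\begin{conj}\label{conj:st}
If $A$ is homogeneous, then $I_A$ is generated in degree at most $\vol(A)$.
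\end{conj}

The conjecture is known for curves \cite{GLP}, for Cohen--Macaulay toric rings
\cite{EG}, in codimension two \cite{PS}, and for certain simplicial toric
varieties \cite{HH,GGG}. The best general bound we know in the literature is
\[
\vol(A)\cdot(n-\rank A),
\]
due to Sturmfels \cite[Lemma 4.6]{St}. It can be quadratic in $\vol(A)$, and it
is also an ingredient in the recent regularity bound of Caviglia and Hilmer
\cite{CH}. Two proposals for removing the second factor, both comparing Graver
bases with circuits, were refuted by Ho\c{s}ten and Thomas
\cite[Example 4.7]{St} and by Tatakis and Thoma \cite{TT}. See \cite{Ho} for
the history. For general prime ideals, McCullough and Peeva \cite{MP} showed
that no polynomial in the degree of the variety bounds the degrees of the
generators.

Our main theorem replaces the second factor by a constant.

\begin{thm}\label{thm:main}
Let $A$ be a homogeneous integer matrix. Every move in a minimal Markov basis
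of $A$ has degree at most $10^6\vol(A)$.
\end{thm}

There is no hypothesis on dimension, codimension, or singularities. The linear
order of growth is best possible, already for hierarchical models
(Example~\ref{ex:sharp}). We have not optimized the constant, and we do not
obtain the constant $1$ of Conjecture~\ref{conj:st}.

We deduce Theorem~\ref{thm:main} from a statement about the existence of tables
with given margins. For a set $\rho$ of columns, let $A/\rho$ be the family of
images of the remaining columns in the group $\zz A/\zz\rho$. Its volume, which
takes torsion into account, is defined in Section~2.

\begin{thm}\label{thm:feas}
Let $A$ be any integer matrix, and let $\beta\in\rr^n_{\ge0}$ satisfy
\[
\sum_{a\notin\rho}\beta_a\ \ge\ 10^5\,\bigl(\vol(A/\rho)-1\bigr)+7\rank(A/\rho)
\]
for every set $\rho$ of columns with $\vol(A/\rho)\ge2$. If $Aw=c$ has an
integer solution and a real solution $w\ge\beta$, then it has a nonnegative
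integer solution.
\end{thm}

Theorem~\ref{thm:feas} is modeled on a consequence of Kneser's theorem
\cite{Kn}: the subsums of a sequence cover a finite abelian group $G$ if every
subgroup $H$ misses at least $|G/H|-1$ of its terms. It is also related to
Brauer's bound on the Frobenius number \cite{Br}, and to the feasibility
criterion of Aliev and Henk \cite{AH}, which asks that every coordinate of a
real solution be large.

Section~2 collects the volume inequalities that we need, and Section~3 proves
three lemmas about rounding. We prove Theorem~\ref{thm:feas} in Section~4. In
Section~5 we show that the fiber of a move of large degree contains a real
point to which Theorem~\ref{thm:feas} applies, and this gives
Theorem~\ref{thm:main}. The last section contains examples and open questions.

\section{From Matrices to Volumes}

Quotients of a matrix by some of its columns may have torsion, so we work in
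slightly greater generality.

\begin{defn}
A \emph{configuration} $B$ is a finite indexed family of generators of an
abelian group $\zz B$. Let $V_B=\zz B\otimes\rr$, let $d=\rank B=\dim V_B$, and
let $T$ be the torsion subgroup of $\zz B$. Spans, cones, and convex hulls are
taken in $V_B$. Let $\Vol_B$ be the Lebesgue measure on $V_B$ for which the
lattice $\zz B/T$ has covolume $d!\,|T|$. Put
\[
P_B=\conv(\{0\}\cup B),\qquad \vol(B)=\Vol_B(P_B).
\]
For $\rho\subseteq B$, the configuration $B/\rho$ consists of the images of
$B\setminus\rho$ in $\zz B/\zz\rho$.
\end{defn}

Thus $\vol(B)$ is a positive integer, equal to $|T|$ when $d=0$. For a
homogeneous matrix it is the usual normalized volume. We write $\MV_B$ for the
mixed volume, scaled so that $\MV_B(K,\ldots,K)=\Vol_B(K)$. For $y\in\rr^B$ and
$S\subseteq B$, we put $By=\sum y_bb$ and $y(S)=\sum_{b\in S}y_b$. We write
$y_S$ for the restriction of $y$ to $S$, $|y|$ for the vector of absolute
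values, and $\|y\|$ for the $1$-norm. Vectors are extended by zero when needed.
A \emph{relation} is a vector $z\in\zz^B$ with $Bz=0$ in $\zz B$. A \emph{real
relation} is a vector $z\in\rr^B$ with $Bz=0$ in $V_B$.

\begin{lemma}\label{lem:mv}
Let $\tau\subseteq B$, $U=\spn\tau$, and $p=\dim U$. Let $Q\subset V_B$ be a
polytope with the same image in $V_B/U$ as $P_B$. If each of the polytopes
$K_1,\ldots,K_p\subset U$ has a translate inside $Q$, then
\[
\Vol_B(Q)\ \ge\ \vol(B/\tau)\cdot\MV_\tau(K_1,\ldots,K_p).
\]
\end{lemma}

\begin{proof}
Mixed volumes are monotone and translation invariant, so the left side is at
least $\MV_B(K_1,\ldots,K_p,Q,\ldots,Q)$. This equals the right side by the
product formula for mixed volumes of bodies lying in a subspace
\cite[Theorem 5.3.1]{Sch}. The normalizations agree because $\Vol_B/d!$ is the
asymptotic density of the group $\zz B$ in $V_B$, and this density is
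multiplicative in exact sequences.
\end{proof}

\begin{cor}\label{cor:vol}
Let $\rho\subseteq\tau\subseteq B$. Let $\sigma\subseteq\tau$ be a basis of
$U=\spn\tau$, with coordinate functions $f_1,\ldots,f_p$.
\begin{enumerate}
\item[(a)] $\vol(B/\rho)\ge\vol(B/\tau)\vol(\tau/\rho)$.
\item[(b)] If $p\ge1$ and $K\subset U$ is a polytope, then
\[
\max_{x\in K}\ \sum_i\bigl(f_i(x)-\min_Kf_i\bigr)\ \le\
\MV_\tau(P_\tau,\ldots,P_\tau,K).
\]
If $K$ has a translate in $P_B$, the right side is at most
$\vol(B)/\vol(B/\tau)$.
\item[(c)] If $y\in\rr^B$ and $By\in U$, then
$\sum_i|f_i(By)|\le2\|y\|\vol(B)/\vol(B/\tau)$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (a) is Lemma~\ref{lem:mv} for $B/\rho$, with all $K_i=P_{\tau/\rho}$. The
facet formula for mixed volumes shows that
$\MV_\tau(P_\sigma,\ldots,P_\sigma,K)$ is the left side of (b) multiplied by
$\Vol_\tau(P_\sigma)\ge1$. With Lemma~\ref{lem:mv}, this gives (b). For a
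segment $K=[0,x]$, the left side of (b) is at least $\frac12\sum_i|f_i(x)|$. If
$\|y\|=1$, then $[0,By]$ is a translate of $[By^-,By^+]\subseteq P_B$. This
gives (c).
\end{proof}

\begin{defn}
Let $B^\circ$ be the set of distinct nonzero images in $V_B$ of the elements of
$B$. A point $\zeta\in B^\circ$ is an \emph{apex} of $B$ if it is not in the
span of the other points of $B^\circ$. We write $\chi_\zeta$ for the linear
form that is $1$ at $\zeta$ and $0$ at the other points.
\end{defn}

The next lemma is a variant of the fact that a lattice polytope of small volume
and large dimension is a lattice pyramid \cite{Ni}.

\begin{lemma}\label{lem:count}
Let $N=\vol(B)$, and let $R\subseteq B$ consist of one element over each apex.
\begin{enumerate}
\item[(a)] At most $4(N-1)$ points of $B^\circ$ are not apexes. In particular,
$\rank B\le|R|+4(N-1)$.
\item[(b)] $\vol(B/R)=N$, and the elements of $B$ lie in at most $4N$
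congruence classes modulo $\zz R$.
\item[(c)] $N=1$ if and only if $\zz B$ is free with basis $B^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be the set of points of $B^\circ$ that are not apexes, and let $T$ be
the torsion subgroup of $\zz B$. The forms $\chi_\zeta$ are integral, so $\zz R$
is a direct summand of $\zz B$ and $P_B$ is an iterated lattice pyramid over
$P_C$. Hence $\vol(B/R)=N$ and $\vol(C)=N/|T|$. There are at most $|T|(|C|+1)$
classes in (b). All the assertions therefore follow once we show that
$|C|\le4(\vol(C)-1)$.

The matroid of $C$ has no coloops, and neither do its contractions. So there is
a chain $\emptyset=\rho_0\subset\cdots\subset\rho_k=C$ in which each
$C_i=\rho_i/\rho_{i-1}$ is a circuit, possibly a loop. Here $k=|C|-\rank C$. A
triangulation of $P_C$ that uses $0$ and all the points of $C$ has at least
$k+1$ maximal simplices, so $k\le\vol(C)-1$.

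Orient the real relation of $C_i$ so that at least half of its entries are
positive. As $b$ runs over these entries, the simplices $P_{C_i\setminus b}$
have disjoint interiors. Hence $|C_i|\le2\vol(C_i)$. By
Corollary~\ref{cor:vol}(a) we have $\prod_i\vol(C_i)\le\vol(C)$, and so
\[
|C|\ \le\ 2k+2\sum_i\bigl(\vol(C_i)-1\bigr)\ \le\ 4\bigl(\vol(C)-1\bigr).\qedhere
\]
\end{proof}

\section{Three Rounding Lemmas}

Our constructions depend on a linear order of the columns, and they use the
late columns sparingly. Different orders are then averaged by means of two
elementary facts.
\begin{itemize}
\item \emph{Summation by parts.} Suppose $\omega\ge0$ is nondecreasing along
the order, and $f(S)\le g(S)$ for every final segment $S$. Then
$\omega\cdot f\le\omega\cdot g$.
\item \emph{Separation.} Let $\Gamma$ be a polyhedral cone, $\mathcal S$ a
finite set, and $x$ a point. Suppose that every linear form $\omega$ that is
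nonnegative on $\Gamma$ satisfies $\min_{\mathcal S}\omega\le\omega(x)$. Then
$x\in\conv(\mathcal S)+\Gamma$.
\end{itemize}

The first lemma says that averaging does not destroy the ability to round. Its
proof is the H\"ormander--Bombieri method of interpolation. The statement was
suggested by the multiplier ideals of Ein, Ishii, and Musta\c{t}\u{a}
\cite{EIM} on nonnormal varieties. It matters that the edges are lattice
vectors, since an average of tiling parallelograms need not cover \cite{CFK}.

\begin{lemma}\label{lem:cover}
Let $\Lambda$ be a lattice of rank $m$. For each $j$ in a finite set, let
$z^j_1,\ldots,z^j_m\in\Lambda$ be linearly independent, and let $\theta_j>0$
with $\sum\theta_j=1$. Then the zonotope
$Z=\sum_{j,r}\theta_j[-z^j_r/2,\,z^j_r/2]$ satisfies
$Z+\Lambda=\Lambda\otimes\rr$.
\end{lemma}

\begin{proof}
Take $\Lambda=\zz^m$ with $m\ge1$, and fix $0<\epsilon<1$. The function
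\[
\varphi(\xi)=(1-\epsilon)\sum_{j,r}\theta_j\log|\sin(\pi z^j_r\cdot\xi)|^2
+\epsilon m\log\sum_{k=1}^m|\sin\pi\xi_k|^2
\]
is plurisubharmonic on $\mathbb C^m$. Near a point $\xi_0\in\zz^m$, the
function $e^{-\varphi}$ is at least a positive constant times
$|\xi-\xi_0|^{-2m}$, so it is not integrable there. On the other hand,
$\prod_r|\sin(\pi z^j_r\cdot\xi)|^{-2(1-\epsilon)}$ is locally integrable for
each $j$. By H\"older's inequality, $e^{-\varphi}$ is locally integrable on
$\mathbb C^m\setminus\zz^m$.

Let $\psi$ be a smooth function that is supported in $|\xi|<1/2$ and equals $1$
near $0$. Then $\int|\bar\partial\psi|^2e^{-\varphi}<\infty$. By H\"ormander's
theorem \cite[Theorem 4.4.2]{Hor}, there is a function $u$ with
\[
\bar\partial u=\bar\partial\psi,\qquad
\int|u|^2e^{-\varphi}(1+|\xi|^2)^{-2}<\infty .
\]
The function $F=\psi-u$ is entire, so $u$ is continuous. The finiteness of the
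integral forces $u$ to vanish on $\zz^m$. Thus $F(0)=1$, and $F$ vanishes on
$\zz^m\setminus\{0\}$.

Let $h$ be the support function of
$Z_\epsilon=(1-\epsilon)Z+\epsilon m[-\frac12,\frac12]^m$. Then
$\varphi(\xi)\le4\pi h(\operatorname{Im}\xi)+O(1)$. The mean value inequality
gives $|F(\xi)|=O\bigl((1+|\xi|)^2e^{2\pi h(\operatorname{Im}\xi)}\bigr)$. By
the Paley--Wiener--Schwartz theorem, $F$ is the Fourier transform of a
distribution supported in $Z_\epsilon$. The sum of the integer translates of
this distribution has Fourier coefficients $F(k)$, $k\in\zz^m$, so it is the
constant $1$. Hence the closed set $Z_\epsilon+\zz^m$ is all of $\rr^m$. Now
let $\epsilon\to0$.
\end{proof}

The second lemma bounds the cost of removing columns from a cone.

\begin{lemma}\label{lem:cap}
Let $\tau\subseteq B_0\subseteq B$, and suppose that $P_{B_0}$ and $P_B$ have
the same image in $V_B/\spn\tau$. Write $B\setminus B_0=\{a_1,\ldots,a_m\}$ and
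$B_j=B_0\cup\{a_1,\ldots,a_j\}$. For every linear order on $\tau$ there are
$p_1,\ldots,p_m\in\nn^\tau$ such that $a_j+Bp_j\in\cone(B_{j-1})$ and
\[
\sum_jp_j(\tau\setminus\rho)\ \le\ \vol(B/\rho)-\vol(B/\tau)
\]
for every initial segment $\rho$ of $\tau$.
\end{lemma}

\begin{proof}
The cone over $B_{j-1}$ is full-dimensional. For each of its facets $G$, let
$f_G$ be the primitive integral inner normal. If $f_G(a_j)<0$, then $G$ does
not contain $\tau$, because $a_j\in\cone(B_0)+\spn\tau$. For each such $G$, put
into $p_j$ exactly $-f_G(a_j)$ copies of the first element of $\tau$ outside
$G$. Then $a_j+Bp_j$ satisfies all the facet inequalities.

Only the facets that contain $\rho$ contribute to $p_j(\tau\setminus\rho)$. Let
$Q_j$ be the image of $P_{B_j}$ in $V_{B/\rho}$. Each contributing $G$ gives a
facet of $Q_{j-1}$ that is visible from $a_j$, and the pyramid over it with
vertex $a_j$ has volume at least $-f_G(a_j)$. These pyramids lie in $Q_j$, and
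their interiors are disjoint from each other and from $Q_{j-1}$. The sum is
therefore at most $\Vol_{B/\rho}(Q_m)-\Vol_{B/\rho}(Q_0)$. The first term is
$\vol(B/\rho)$. The second is at least $\vol(B/\tau)$ by Lemma~\ref{lem:mv}.
\end{proof}

\begin{rmk}
We use this lemma as follows. Suppose $g_j\in\cone(B_0)$ and
$a_j+g_j\in\cone(B_{j-1})$ for all $j$. These conditions are convex in the
$g_j$, and they imply
\begin{equation}\label{eq:delete}
\cone(B_m)+\textstyle\sum_jg_j\ \subseteq\ \nn\{a_1,\ldots,a_m\}+\cone(B_0).
\end{equation}
Indeed, for $j=m,\ldots,1$ in turn, set aside the integer part of the
coefficient of $a_j$. If $f$ is the fractional part, then
$fa_j+g_j=f(a_j+g_j)+(1-f)g_j$ lies in $\cone(B_{j-1})$.
\end{rmk}

The third lemma produces independent relations of small total length. We build
a spanning tree on the lattice points in the parallelepipeds of a placing
triangulation. We then walk around the tree, as in the classical tree-doubling
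argument for the traveling salesman problem.

\begin{lemma}\label{lem:tree}
Let $D=(b_1,\ldots,b_n)$ be a configuration, and suppose that some homomorphism
$\zz D\to\zz$ sends every $b_i$ to $1$. Put $D_s=\{b_1,\ldots,b_s\}$ and
$J=\{i:b_i\in\spn D_{i-1}\}$. There are a vector $t\in\nn^D$ and relations
$C_i$, $i\in J$, with the following properties.
\begin{enumerate}
\item[(a)] $t(D\setminus D_s)\le\vol(D/D_s)-1$ for $0\le s\le n$.
\item[(b)] $C_i$ is supported on $D_i$ and has nonzero $i$th entry. Hence the
$C_i$ with $i\le s$ form a basis of the real relations of $D_s$.
\item[(c)] For every $I\subseteq J$, the span of $\{C_i:i\in I\}$ has a basis
of relations
\[
z_r=(p_r-q_r)-(p'_r-q'_r),\qquad p_r,q_r,p'_r,q'_r\in\nn^D,
\]
such that $D(p_r-q_r)$ and $D(p'_r-q'_r)$ lie in $\cone(D)$, and
$\sum_r(p_r+p'_r)\le2(t+\mathbf 1_I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in\cone(D)$, let $\lambda(x)$ be the \emph{minimal solution}: the
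nonnegative real solution of $D\lambda=x$ for which
$(\lambda_n,\ldots,\lambda_1)$ is lexicographically smallest. Its support is
linearly independent, and every nonnegative vector supported inside it is again
a minimal solution. Both facts follow by perturbing $\lambda(x)$, and they hold
for any configuration.

Let $\delta$ be a positive combination of the basis $\{b_i:i\notin J\}$, with
coefficients less than $1$. Take it small enough that $x+\delta\in\cone(D)$
implies $x\in\cone(D)$ for $x\in\zz D$. Take it generic, so that no point of
$\zz D+\delta$ lies in a hyperplane spanned by elements of $D$.

Call $x\in\zz D$ a \emph{state} if $x+\delta\in\cone(D)$ and all entries of
$\lambda^x:=\lambda(x+\delta)$ are less than $1$. There are finitely many
states, and the support of each $\lambda^x$ is a basis. The \emph{step of color
$i$} from a state $x$ has as \emph{input} the $i$th unit vector and as
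\emph{output} $q=\lfloor\lambda(x+b_i+\delta)\rfloor$. It ends at the state
$x+b_i-Dq$.

The \emph{$s$-tail} of $x$ is $(\lambda^x_n,\ldots,\lambda^x_{s+1})$, and we
compare tails lexicographically. Call $x$ \emph{$s$-settled} if its $s$-tail is
the minimal solution for the image of $x+\delta$ in the configuration $D/D_s$.
The state $0$ is $s$-settled for all $s$. If $i\le s$, then the $s$-tail of
$\lambda(x+b_i+\delta)$ is at most that of $\lambda^x$. So a step of color at
most $s$ never increases the $s$-tail. If it starts at an $s$-settled state,
then it keeps the $s$-tail, its output is supported on $D_s$, and it ends at an
$s$-settled state.

The $s$-settled states lie in at most $\vol(D/D_s)$ classes modulo $\zz D_s$.
To see this, note that their tails are supported on bases $\sigma$ of $D/D_s$
and have entries in $(0,1)$ there. A given $\sigma$ accounts for at most
$\Vol_{D/D_s}(P_\sigma)$ classes. The simplices $P_\sigma$ that occur have
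disjoint interiors, because minimal solutions are unique.

We now construct forests $\mathcal F_0\subseteq\cdots\subseteq\mathcal F_n$ on
the set of states. The edges of $\mathcal F_s$ will be steps of color at most
$s$, directed toward the roots. Its roots will be $s$-settled and pairwise
incongruent modulo $\zz D_s$, and $0$ will be one of them. The forest
$\mathcal F_0$ has no edges.

Suppose that $\mathcal F_{s-1}$ is given. For a root $x$, let $x^*$ be the root
reached by taking the step of color $s$ and then following $\mathcal F_{s-1}$.
Since $x$ is $(s-1)$-settled, the support of $\lambda^x$ contains a basis of
$\spn D_{s-1}$. So $\lambda^x$ plus the $s$th unit vector is a solution
$\lambda'$ for $x+b_s+\delta$ that is positive on a spanning subset of $D_s$.
There are three cases.

\emph{The root $x$ is not $s$-settled.} We can move the $s$-tail of $\lambda'$
slightly toward the minimal one, and compensate in the positive entries on
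$D_s$. So $x^*$ has a strictly smaller $s$-tail than $x$. We add the step of
color $s$ at every such root.

\emph{The root $x$ is $s$-settled and $s\notin J$.} Let $x'$ be an $s$-settled
root with $x-x'\in kb_s+\zz D_{s-1}$ for an integer $k$. Then $x$ and $x'$ have
the same $s$-tail, so $k=\lambda^x_s-\lambda^{x'}_s$. Hence $k=0$ and $x=x'$.
We add no edge.

\emph{The root $x$ is $s$-settled and $s\in J$.} Here $\lambda^x_s=0$, and the
entry $\lambda'_s=1$ can be decreased by changing entries on $D_{s-1}$. So the
step of color $s$ does not output $b_s$. Neither do the steps that follow it,
since they keep the $s$-tail and do not increase the $(s-1)$-tail. Hence $x^*$
is $s$-settled and $x^*\equiv x+b_s$ modulo $\zz D_{s-1}$. It follows that
$x\mapsto x^*$ cyclically permutes the $s$-settled roots in each class modulo
$\zz D_s$. We add the step of color $s$ at all roots of each cycle but one, and
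we keep $0$ as a root.

These additions create no cycle, and the remaining roots are as required. The
forest $\mathcal F_n$ is a tree with root $0$. Let $t_i$ be the number of its
edges of color $i$. Then $t(D\setminus D_s)+1$ is the number of roots of
$\mathcal F_s$, which proves (a).

For $i\in J$, let $x_i$ be the end of the step of color $i$ from $0$. Let $W_i$
be the closed walk that takes this step and then follows the tree to $0$. Let
$C_i$ be the total input minus the total output of $W_i$. The third case above
shows that $W_i$ uses colors at most $i$ and outputs only elements of
$D_{i-1}$. This proves (b).

For (c), list $I=\{i_1,\ldots,i_k\}$ in the order in which a depth-first
traversal of the tree meets the states $x_i$. Put $z_r=C_{i_r}-C_{i_{r+1}}$ for
$r<k$, and $z_k=C_{i_k}$. For $r<k$, stop the walks $W_{i_r}$ and $W_{i_{r+1}}$
at the state where their tree paths meet, and let $(p_r,q_r)$ and $(p'_r,q'_r)$
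be their inputs and outputs. Then $D(p_r-q_r)=D(p'_r-q'_r)$ is a state, so it
lies in $\cone(D)$. For $r=k$, use $W_{i_k}$ and the empty walk. Altogether,
each tree edge and each initial step is used at most twice.
\end{proof}

\section{Proof of the Feasibility Theorem}

Let $A$ be a configuration in a lattice, let $V=V_A$, and let $K\ge10^5$. Put
$\kappa=6+10^5/K$. Call $\beta\in\rr^A_{\ge0}$ \emph{$K$-deep} if
\[
\beta(A\setminus\rho)\ \ge\ K\bigl(\vol(A/\rho)-1\bigr)+\kappa\rank(A/\rho)
\qquad\text{whenever }\vol(A/\rho)\ge2 .
\]
We prove the following statement by induction on $|A|$, for all $K\ge10^5$ at
once. The case $K=10^5$ is Theorem~\ref{thm:feas}.
\begin{quote}
\emph{If $\beta$ is $K$-deep and $c\in\zz A\cap(A\beta+\cone A)$, then
$c\in\nn A$.}
\end{quote}
If $\vol(A)=1$, this follows from Lemma~\ref{lem:count}(c). Otherwise we choose
a proper subset $\tau$ of $A$, and we find nonnegative integer values for the
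coordinates outside $\tau$. We do this so that the remainder satisfies the
hypotheses on $\tau$, with $4K/3$ in place of $K$.

\medskip\noindent\textbf{Step 1: The subset $\tau$.}
Among the sets $\rho\subseteq A$ with $\vol(A/\rho)\ge2$, let $\tau$ minimize
\[
\beta(A\setminus\rho)-\tfrac{3K}{4}\vol(A/\rho)-\kappa\rank(A/\rho).
\]
Put $N=\vol(A/\tau)\ge2$ and $O=A\setminus\tau\neq\emptyset$. Since $\beta$ is
$K$-deep, the minimum is at least $KN/4-K$. Minimality then gives
\begin{align}
\beta(A\setminus\rho)&\ge KN/4
&&\text{if }\vol(A/\rho)\ge2,\label{eq:up}\\
\beta(\tau\setminus\rho)&\ge\tfrac{3K}{4}\bigl(\vol(A/\rho)-N\bigr)
+\kappa\rank(\tau/\rho)&&\text{if }\rho\subseteq\tau.\label{eq:down}
\end{align}

Suppose $\tau$ is linearly ordered, and let $\omega\in\rr^\tau_{\ge0}$ be
nondecreasing along the order. The \emph{light part} of $\tau$ is the shortest
initial segment $\rho$ with $\beta(\tau\setminus\rho)\le KN/4$. By
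\eqref{eq:down}, it satisfies $\vol(A/\rho)\le4N/3$. For $d\in\spn\rho$, let
$[d]\in\rr^\rho$ be the coordinate vector of $d$ in the basis chosen greedily
from $\rho$. We claim that
\begin{equation}\label{eq:light}
\omega\cdot\bigl|[Ay]\bigr|\le\eta\|y\|\quad\text{whenever }Ay\in\spn\rho,
\qquad\text{where }\eta=\frac{11\,\omega\cdot\beta_\tau}{KN}.
\end{equation}
Indeed, let $\rho'\subsetneq\rho$ be an initial segment. Then
$N<4\beta(\tau\setminus\rho')/K$, so \eqref{eq:down} gives
$\vol(A/\rho')\le16\beta(\tau\setminus\rho')/(3K)$. Apply
Corollary~\ref{cor:vol}(c) to $\rho/\rho'\subseteq A/\rho'$. Since
$\vol(A/\rho)\ge N$, we obtain
\[
\bigl|[Ay]\bigr|(\rho\setminus\rho')\ \le\
\frac{11\|y\|}{KN}\,\beta(\tau\setminus\rho').
\]
Now \eqref{eq:light} follows by summation by parts.

\medskip\noindent\textbf{Step 2: Classes, and the subset $A'$.}
Let $R\subseteq O$ consist of one element over each apex of $A/\tau$. Divide
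$O$ into \emph{classes} by congruence modulo $\zz(\tau\cup R)$. By
Lemma~\ref{lem:count}(b), there are at most $4N$ classes, and
$\vol(A/(\tau\cup R))=N$. For $y\in\rr^A$, let $\pi(y)$ be the vector of the
totals $y(X)$ over the classes $X$. For $S\subseteq A$, let $\phi(S)\le4N$ be
the rank of the image under $\pi$ of the group of relations of $S$.

Choose $F\subseteq O$ to maximize $\beta(F)-6\phi(\tau\cup F)$, and put
$A'=\tau\cup F$. Comparing $F$ with $O$ gives $\beta(A\setminus A')\le24N$. By
\eqref{eq:up}, it follows that $\vol(A/A')=1$, and that
\begin{equation}\label{eq:up2}
\beta(A'\setminus S)\ge24N\qquad\text{if }\vol(A/S)\ge2.
\end{equation}
Let $S\subseteq A'$. Comparing $F$ with $F\cap S$ gives
$\phi(A')-\phi(\tau\cup S)\le\beta(F\setminus S)/6$. Next,
$\phi(\tau\cup S)-\phi(S)\le\rank(\tau/(\tau\cap S))$. The reason is that a real
relation $z$ of $\tau\cup S$ with $Az_\tau\in\spn(\tau\cap S)$ agrees on $O$
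with a real relation of $S$. By \eqref{eq:down}, this rank is at most
$\beta(\tau\setminus S)/6$. Therefore
\begin{equation}\label{eq:phi}
\phi(A')-\phi(S)\le\beta(A'\setminus S)/6\qquad\text{for all }S\subseteq A'.
\end{equation}
Let $\Lambda$ be the image under $\pi$ of the group of relations of $A'$.

Let $E\subseteq O$ consist of one element over each point of $(A/\tau)^\circ$,
taken from $F$ whenever possible. Let $E_0$ be the set of elements of $E$ that
do not lie over apexes, so that $|E_0|\le4N$. Put $A''=A'\cup E_0$. Form $B_0$
by adding to $A'$ one element of $A''$ over each point of $(A''/A')^\circ$.
Since $\vol(A/A')=1$, the added elements map to part of a basis of the free
group $\zz A/\zz A'$. Write $A''\setminus B_0=\{a_1,\ldots,a_m\}$, where
$m\le4N$, and put $B_j=B_0\cup\{a_1,\ldots,a_j\}$.

\medskip\noindent\textbf{Step 3: A reserve of size $O(N)$.}
We keep track of the mass on $O$ by an extra coordinate. In $V\times\rr$, put
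$\hat a=(a,1)$ for $a\in O$, put $\hat a=(a,0)$ for $a\in\tau$, and put
$o=(0,1)$. Write $\hat Ay=\sum y_a\hat a$. Let $\Gamma(B)$ be the cone
generated by $o$ and the vectors $\hat a$ with $a\in B$.

\begin{claim}
There are $\alpha,\gamma\in\rr^{A'}_{\ge0}$ and $g_1,\ldots,g_m\in\Gamma(A')$
such that:
\begin{enumerate}
\item[(i)] $\alpha\le\beta/2$ and $\|\alpha\|\le12N$;
\item[(ii)] $\hat a_j+g_j\in\Gamma(B_{j-1})$ for all $j$;
\item[(iii)] every coset of $\Lambda$ in $\Lambda\otimes\rr$ contains
$\pi(\varepsilon)$ for some real relation $\varepsilon$ of $A'$ with
$|\varepsilon|\le\gamma$;
\item[(iv)] $\hat A\alpha+\frac{352}{K}\hat A\beta_\tau+12N\,o
\ \in\ \sum_jg_j+\hat A\gamma+\Gamma(A')$.
\end{enumerate}
\end{claim}

\begin{proof}
Fix a linear order on $A'$. We construct data that depend only on this order.
Let $\omega$ be any linear form that is nonnegative on $\Gamma(A')$ and whose
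values $\omega_a=\omega(\hat a)$ are nondecreasing along the order. Let $\rho$
be the light part of $\tau$, and let $\eta$ be as in \eqref{eq:light}.

In the group $(\zz A/\zz\rho)\oplus\zz$, let $D''$ consist of $(0,1)$ and the
elements $(a,1)$ for $a\in A''\setminus\rho$. Define $D'\subseteq D''$ in the
same way from $A'$. Order $D'$ with $(0,1)$ first and the rest as in $A'$. When
we apply $A$, $\hat A$, $\pi$, or $\omega$ to a vector indexed by $D''$, we
ignore its entry at $(0,1)$. Both $D'$ and $D''$ have volume at most
$\vol(A/\rho)\le4N/3$. If $S$ is an initial segment of $A'$, then their
quotients by the corresponding initial segment of $D'$, which includes $(0,1)$,
have volume at most
\[
v(S):=\vol\bigl(A/(\rho\cup S)\bigr)\le4N/3 .
\]

Apply Lemma~\ref{lem:cap} to $D''$, with $D'$ in the role of $\tau$ and with
$a_1,\ldots,a_m$ as the elements to be removed. We get $p_j\in\nn^{D'}$ with
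$(a_j,1)+D'p_j=D''q_j$, where $q_j\ge0$ is supported on $(0,1)$ and $B_{j-1}$.
The last coordinate shows that $\|q_j\|=1+\|p_j\|$. The vector
$d_j=a_j+Ap_j-Aq_j$ lies in $\spn\rho$. Put
\[
g_j=\hat A\bigl(p_j+[d_j]^-\bigr)+\|p_j\|\,o .
\]
Then $\hat a_j+g_j$ equals $\hat A(q_j+[d_j]^+)$ plus a nonnegative multiple of
$o$, so (ii) holds. By \eqref{eq:light},
\begin{equation}\label{eq:gcost}
\omega(g_j)\le\omega\cdot p_j+2\eta\,(1+\|p_j\|)+\omega(o)\|p_j\| .
\end{equation}

Next apply Lemma~\ref{lem:tree} to $D'$. Choose $I\subseteq J$ greedily, in
increasing order, so that the $\pi(C_i)$ with $i\in I$ form a basis of
$\Lambda\otimes\rr$. Then $|I|\le4N$. For an initial segment $S$ of $A'$, the
number of elements of $I$ outside $S$ is $\phi(A')-\phi(\rho\cup S)$. Each
relation $z=(p-q)-(p'-q')$ from Lemma~\ref{lem:tree}(c) satisfies
$Az\in\zz\rho$. Hence $\tilde z=z-[Az]$ is a real relation of $A'$, and
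$\pi(\tilde z)\in\Lambda$. The vectors $\pi(\tilde z)$ form a basis of
$\Lambda\otimes\rr$. Put $\gamma=\frac12\sum_z|\tilde z|$.

To estimate $\omega\cdot\gamma$, write $D'(p-q)=D'\mu$ with $\mu\ge0$. Then
$\|q\|+\|\mu\|=\|p\|$ and $A(q+\mu-p)\in\spn\rho$. So \eqref{eq:light} gives
\[
\omega\cdot q\ \le\ \omega\cdot(q+\mu)\ \le\
\omega\cdot p+\bigl(2\eta+\omega(o)\bigr)\|p\| .
\]
The same holds for $p'$ and $q'$, and $\|z\|\le2\|p+p'\|$. Using
\eqref{eq:light} once more, we find
\begin{equation}\label{eq:zcost}
\tfrac12\,\omega\cdot|\tilde z|\ \le\
\omega\cdot(p+p')+\bigl(2\eta+\omega(o)\bigr)\|p+p'\| .
\end{equation}

Put $\nu=\sum_jp_j+2(t+\mathbf 1_I)$. Then
$\|\nu\|\le\frac43N+\frac83N+8N=12N$. For an initial segment $S$ of $A'$, the
inequalities \eqref{eq:up2} and \eqref{eq:phi} give
\[
\nu(A'\setminus S)\le3\bigl(v(S)-1\bigr)+2\bigl(\phi(A')-\phi(\rho\cup S)\bigr)
\le\left(\tfrac16+\tfrac13\right)\beta(A'\setminus S).
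\]
Define $\alpha$ by $\alpha(A'\setminus S)=\min\{\beta(A'\setminus S)/2,\,12N\}$
for all initial segments $S$. Then (i) holds, and
$\omega\cdot\nu\le\omega\cdot\alpha$ by summation by parts. Adding up
\eqref{eq:gcost} and \eqref{eq:zcost}, we obtain
\[
\omega\Bigl(\sum_jg_j+\hat A\gamma-\hat A\alpha\Bigr)
\le32N\eta+12N\omega(o)
=\omega\Bigl(\tfrac{352}{K}\hat A\beta_\tau+12N\,o\Bigr).
\]

Every linear form that is nonnegative on $\Gamma(A')$ is compatible with one of
the finitely many orders. By separation, some convex combination of the data
$(\alpha,\gamma,g_1,\ldots,g_m)$ satisfies (iv). Conditions (i) and (ii) are
convex. Condition (iii) for the combination follows from
Lemma~\ref{lem:cover}, applied to the vectors $\pi(\tilde z)$.
\end{proof}

\noindent\textbf{Step 4: Making the class totals integral.}
Apply Lemma~\ref{lem:cap} to $\tau\subseteq\tau\cup E\subseteq A$. By
\eqref{eq:down}, for each order on $\tau$ the resulting vectors have total mass
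at most $\frac2K\beta(\tau\setminus\rho)$ outside each initial segment $\rho$.
Summation by parts, separation for $\cone(\tau)$, and \eqref{eq:delete} now
give
\[
\cone(A)+\tfrac2KA\beta_\tau\ \subseteq\ \nn O+\cone(\tau\cup E).
\]
Put $\beta'=(1-354/K)\beta_\tau-\alpha_\tau\ge0$. Since
$c\in A\beta+\cone(A)$, we can write
\[
c=Aw+A\beta'+A\alpha+\tfrac{352}{K}A\beta_\tau+Ax .
\]
Here $w\in\nn^O$, and $x\ge0$ is supported on $\tau\cup E$ with entries less
than $1$ on $E$.

Let $a\in E$ lie over an apex $\zeta$ of $A/\tau$, and let $O_\zeta$ be the set
of all elements over $\zeta$. Applying $\chi_\zeta$ to the last equation shows
that $x_a+\alpha(O_\zeta)$ is an integer. If $O_\zeta$ misses $F$, this forces
$x_a=0$. If $O_\zeta$ meets $F$, then $a\in F$. So the restriction $x^1$ of $x$
to $E\setminus E_0$ is supported on $F$, and its distance from $\zz^F$ in the
$1$-norm is at most $12N$.

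The vector $x^0=x-x^1$ is supported on $A''$, and $x^0(O)\le4N$. Add
$\hat Ax^0$ to (iv), and apply \eqref{eq:delete} in $V\times\rr$, using (ii).
This yields
\[
\hat Ax^0+\hat A\alpha+\tfrac{352}{K}\hat A\beta_\tau+12N\,o
=\hat A(w'+y+\gamma)+h\,o,
\]
where $w'\in\nn^O$, $h\ge0$, and $y\ge0$ is supported on $B_0$. The last
coordinate shows that $y(O)+\gamma(O)\le28N$. Reducing $c$ modulo $\spn A'$
shows that $y$ is integral on $B_0\setminus A'$. Move these entries of $y$, and
also $w'$, into $w$. We then have
\[
c':=c-Aw=A(\beta'+x^1+y+\gamma)\ \in\ \zz A\cap\spn A'=\zz A'.
\]

Choose $w_0\in\zz^{A'}$ with $Aw_0=c'$. Then $\beta'+x^1+y+\gamma-w_0$ is a real
relation of $A'$, so its image under $\pi$ lies in $\Lambda\otimes\rr$. By
(iii), we can choose $\varepsilon$, and change $w_0$ by a relation, so that
$y'=x^1+y+\gamma+\varepsilon$ satisfies
\[
y'\ge0,\qquad c'=A\beta'+Ay'=Aw_0,\qquad\pi(y')=\pi(w_0).
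\]
The distance from $y'_F$ to $\zz^F$ is at most $12N+2\cdot28N=68N$.

\medskip\noindent\textbf{Step 5: Rounding inside the classes.}
Let $\mathcal X$ be the set of linear forms $\chi$ on $\spn\tau$ with three
properties: $\chi$ takes only the values $0$ and $1$ on $\tau$; its zeros in
$\tau$ span a hyperplane; and its support $\tau_\chi$ has
$\beta(\tau_\chi)\le KN/4$. By \eqref{eq:down}, each of them has
$\beta(\tau_\chi)\ge6$. Extend these forms to $\spn(\tau\cup R)$ by zero on
$R$. Let $\mathcal X^+$ consist of them and of the forms $\chi_\zeta$ for the
apexes $\zeta$ of $A/\tau$. For $\chi\in\mathcal X^+$ and $a\in F$, put
\[
e_\chi(a)=\max\{\chi(a-a'):a'\in F\text{ lies in the class of }a\}\in\nn .
\]

Take $\chi,\chi'\in\mathcal X^+$, possibly equal, and let $\sigma$ be the set of
their common zeros in $\tau\cup R$. By \eqref{eq:down},
\[
\vol(A/\sigma)\le\vol(A/(\sigma\cap\tau))\le5N/3<2\vol(A/(\tau\cup R)).
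\]
Hence $(\tau\cup R)/\sigma$ has volume $1$, and its distinct nonzero elements
form a lattice basis. The zeros of $\chi$ span a hyperplane, so $\chi$ is a
coordinate function of this basis, and so is $\chi'$. It follows that the sets
$\tau_\chi$, $\chi\in\mathcal X$, are pairwise disjoint. Now apply
Corollary~\ref{cor:vol}(b) in $A/\sigma$ to a translate of $\conv(X\cap F)$,
where $X$ is a class. It shows that $e_\chi(a)\le1$, and that
$e_\chi(a)+e_{\chi'}(a)\le1$ if $\chi\neq\chi'$. So for each $a\in F$, at most
one $e_\chi(a)$ is nonzero, and it then equals $1$.

We thus have two families of disjoint subsets of $F$: the classes, and the sets
$F_\chi=\{a:e_\chi(a)=1\}$. Their joint incidence matrix is totally unimodular.
So $y'_F$ is a convex combination of integer vectors $w''$ in which every entry,
and the total over every one of these sets, is the floor or the ceiling of the
corresponding value for $y'_F$. An entry with fractional part $f$ changes on
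average by $2f(1-f)\le2\min\{f,1-f\}$. We can therefore choose $w''\in\nn^F$
with $\|y'_F-w''\|\le136N$.

The class totals are unchanged. Hence $d=A(y'_F-w'')$ lies in
$\spn(\tau\cup R)$, and $\chi(d)=(y'-w'')(F_\chi)$ for $\chi\in\mathcal X^+$.
In particular,
\[
|\chi(d)|<1,\qquad\sum_{\chi\in\mathcal X^+}|\chi(d)|\le136N .
\]
Put $c''=c'-Aw''=A\beta'+Ay'_\tau+d$. Since $\pi(w'')=\pi(w_0)$, we have
$c''\in\zz(\tau\cup R)$. Its coefficients on $R$ are the integers
$\chi_\zeta(c'')=\chi_\zeta(d)$, so they vanish. Thus $c''\in\zz\tau$ and
$d\in\spn\tau$.

\medskip\noindent\textbf{Step 6: The remainder is deep.}
For $\chi\in\mathcal X$, let $u_\chi=\beta_{\tau_\chi}/\beta(\tau_\chi)$, and
put $\alpha'=\sum_{\chi\in\mathcal X}|\chi(d)|\,u_\chi$. Then
$\alpha'\le\beta/6$ and $\|\alpha'\|\le136N$.

Let $\ell$ be a linear form that is nonnegative on $\tau$. Order $\tau$ by the
values of $\ell$, and let $\rho$ be the light part. Since $\vol(A/\rho)<2N$, we
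have $\vol(\tau/\rho)=1$. The coordinate functions $\chi_1,\ldots,\chi_k$ of the
basis $(\tau/\rho)^\circ$ belong to $\mathcal X$. The vector
$d-\sum_i\chi_i(d)Au_{\chi_i}$ lies in $\spn\rho$, and it is the image under $A$
of a vector of norm at most $272N$. By \eqref{eq:light},
\[
\ell(d)\ \ge\ -\ell(A\alpha')-\tfrac{2992}{K}\,\ell(A\beta_\tau).
\]
As $\ell$ was arbitrary, $d+A\alpha'+\frac{2992}{K}A\beta_\tau\in\cone(\tau)$.
Therefore $c''\in A\beta''+\cone(\tau)$, where
\[
\beta''=(1-3400/K)\,\beta_\tau-\alpha_\tau-\alpha'\ \ge\ 0 .
\]

It remains to check that $\beta''$ is $(4K/3)$-deep for $\tau$. Let
$\rho\subseteq\tau$ have $v=\vol(\tau/\rho)\ge2$, and put $r=\rank(\tau/\rho)$.
We have $\vol(A/\rho)\ge Nv$ by Corollary~\ref{cor:vol}(a). Using
\eqref{eq:down}, together with $N\ge2$ and $\kappa\le7$, we get
\begin{align*}
\beta''(\tau\setminus\rho)
&\ge\Bigl(1-\frac{3400}{K}\Bigr)\Bigl(\frac{3K}{4}N(v-1)+\kappa r\Bigr)-148N\\
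&\ge2\Bigl(\frac{3K}{4}-2698\Bigr)(v-1)+\Bigl(6+\frac{76200}{K}\Bigr)r\\
&\ge\frac{4K}{3}(v-1)+\Bigl(6+\frac{10^5}{4K/3}\Bigr)r .
\end{align*}
By induction, $c''\in\nn\tau$. Hence $c=Aw+Aw''+c''\in\nn A$. \hfill$\Box$

\section{Proof of the Degree Bound}

Let $A$ be homogeneous. Repeating a column adds only a linear generator to
$I_A$, and all minimal generating sets of $I_A$ have the same degrees. So we may
assume that the columns are distinct. Put $C=10^6$, and let $g$ be a move of
degree greater than $C\vol(A)$.

Write $h\sqsubseteq g$ if $h^+\le g^+$ and $h^-\le g^-$. For $\rho\subseteq A$,
let $f(\rho)$ be the maximum of $\|h\|/2$ over the real relations
$h\sqsubseteq g$ supported on $\rho$. Then $f(A)>C\vol(A)$. Let $B\subseteq A$
be minimal with $f(B)>C\vol(B)$, and let $h$ attain $f(B)$. By minimality and
Corollary~\ref{cor:vol}(a), the support of $h$ is all of $B$.

\begin{lemma}\label{lem:stable}
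Let $\rho\subsetneq B$, let $N=\vol(B/\rho)$, and let $k$ be the number of
apexes of $B/\rho$. Then
\[
|h|(B\setminus\rho)\ \ge\ \max\bigl\{\tfrac23C(N-1),\ Ck\bigr\}.
\]
\end{lemma}

\begin{proof}
Put $e=\vol(B)$ and $s=|h|(B\setminus\rho)$. Write $h_\rho=h_0+h_1$, where
$h_0\sqsubseteq h_\rho$ is a real relation of largest norm. The minimality of
$B$ gives $\|h_0\|\le2C\vol(\rho)$. Hence
\begin{equation}\label{eq:split}
2Ce<\|h\|\le2C\vol(\rho)+\|h_1\|+s .
\end{equation}
Let $d=Bh_1=-Bh_{B\setminus\rho}$. Consider the real solutions $y$ of $By=d$
that are supported on the support of $h_1$ and agree with $h_1$ in sign wherever
they are nonzero. By the choice of $h_0$, they form a bounded polyhedron. The
norm is linear on this polyhedron, so it is maximized at a vertex, and a vertex
has independent support. Extend this support to a basis $\sigma\subseteq\rho$ of
$\spn\rho$, with coordinate functions $f_i$. Then
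\begin{equation}\label{eq:vertex}
\|h_1\|\le\textstyle\sum_i|f_i(d)| .
\end{equation}

By Corollary~\ref{cor:vol}, we have $\|h_1\|\le2se/N$ and $\vol(\rho)\le e/N$.
Since $N\le e$, the inequality \eqref{eq:split} gives $2Ce<(2C+3s)e/N$. This is
the first bound.

For the second bound, it suffices to show that $|h|(X)\ge C$ when $X$ is the set
of elements over one apex of $B/\rho$. Replace $\rho$ by $B\setminus X$, and
keep the notation above. Now $\rho$ spans the kernel of a linear form that
equals $1$ on $X$. For a segment $L\subseteq\conv(X)$, integrating over the
level sets of this form gives
\begin{equation}\label{eq:cayley}
e\ \ge\ \Vol_B\bigl(\conv(P_\rho\cup L)\bigr)\ \ge\
\vol(\rho)+\MV_\rho(P_\rho,\ldots,P_\rho,L).
\end{equation}
We have $h(X)=0$, so $X$ contains two distinct points. Then \eqref{eq:cayley}
shows that the integer $e-\vol(\rho)$ is at least $1$. Moreover,
$d=\frac s2(x-x')$ for some $x,x'\in\conv(X)$. Combining \eqref{eq:vertex},
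Corollary~\ref{cor:vol}(b), and \eqref{eq:cayley}, we find
$\|h_1\|\le s(e-\vol(\rho))$. So \eqref{eq:split} gives
$2C(e-\vol(\rho))<2s(e-\vol(\rho))$, that is, $s>C$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:main}}:
Put $\beta=|h|/4$. In the notation of Lemma~\ref{lem:stable},
\[
\beta(B\setminus\rho)\ \ge\ \frac{2C}{15}(N-1)+\frac{C}{20}\,k
\ \ge\ 10^5(N-1)+7\bigl(4(N-1)+k\bigr).
\]
By Lemma~\ref{lem:count}(a), we have $\rank(B/\rho)\le4(N-1)+k$. So $\beta$
satisfies the hypothesis of Theorem~\ref{thm:feas} for $B$.

The relation $h$ has full support and the columns are distinct, so $B$ has no
apex. Hence $|B|\le4\vol(B)$. Since $\|h^+\|=\|h^-\|>C\vol(B)$, there are
$a,b\in B$ with $h_a\ge4$ and $h_b\le-4$. The vector $g^+_B-h/2$ is a real
solution of $By=Bg^+_B$, and it is at least $|h|/2$. It remains at least $\beta$
after we subtract $1$ from its entries at $a$ and $b$. By
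Theorem~\ref{thm:feas},
\[
Bg^+_B-a-b\in\nn B .
\]
Adding back $a$, $b$, and the entries of $g^+$ outside $B$, we obtain a table
$w$ in the fiber of $g^+$ with $w_a>0$ and $w_b>0$.

Now $g^+_a>0$ and $g^-_b>0$. In the identity
\[
x^{g^+}-x^{g^-}=\bigl(x^{g^+}-x^w\bigr)+\bigl(x^w-x^{g^-}\bigr),
\]
the first summand lies in $x_aI_A$ and the second lies in $x_bI_A$. So the
binomial of $g$ is generated by elements of smaller degree, and $g$ belongs to
no minimal Markov basis. \hfill$\Box$

\begin{rmk}
In the language of \cite{HS}, the identity $g=(g^+-w)+(w-g^-)$ is a
semiconformal decomposition. It need not be conformal, so the proof gives no
bound for Graver bases.
\end{rmk}

\section{Examples and Extensions}

In both theorems, the linear dependence on the volume cannot be improved.

\begin{ex}\label{ex:sharp}
Consider $2\times\cdots\times2$ tables with $k$ factors and with all
$(k-1)$-way margins fixed. The kernel of this hierarchical model is spanned by a
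single move, whose entries are $\pm1$ according to the parity of the cell. The
toric variety is a hypersurface, so both the degree of the move and $\vol(A)$
equal $2^{k-1}$.
\end{ex}

\begin{ex}
Let $A=(a\ \,b)$ with coprime $1<a<b$. The quotients by $\emptyset$, $\{a\}$,
and $\{b\}$ have volumes $b$, $a$, and $b$. So Theorem~\ref{thm:feas} applies
with $\beta=10^5(b,a)$, and it shows that $\nn A$ contains every integer
$c\ge2\cdot10^5ab$. The largest integer outside $\nn A$ is $ab-a-b$.
\end{ex}

Theorem~\ref{thm:feas} allows the required mass to be shared among the cells of
a table. The more redundant the columns are, the less each cell must carry.

\begin{cor}
Let $q\ge1$, and suppose that the columns of $A$ still generate $\zz A$ after
any $q-1$ of them are deleted. Let $c\in\zz A$. If $Aw=c$ has a real solution
with all entries at least $(10^5\vol(A)+7\rank A)/q$, then it has a nonnegative
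integer solution.
\end{cor}

\begin{proof}
If $\vol(A/\rho)\ge2$, then $\rho$ does not generate $\zz A$, so it omits at
least $q$ columns. Also $\vol(A/\rho)\le\vol(A)$. Now apply
Theorem~\ref{thm:feas}.
\end{proof}

Two questions are left open, besides the exact constant in
Conjecture~\ref{conj:st}. The first is whether Graver bases satisfy a linear
bound. A version of Theorem~\ref{thm:feas} with upper bounds on the entries
would be the natural tool. The second is whether the Castelnuovo--Mumford
regularity of $I_A$ is $O(\vol(A))$. Our argument produces one table in a fiber,
whereas this would require control of the higher homology of the fiber.

\end{document}
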